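\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=160mm,textheight=220mm]{geometry}

\newcommand{\colim}{\operatornamewithlimits{colim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\AAA}{\mathrm{A}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\ifin}{\mathrm{ifin}}
\newcommand{\cC}{\mathcal{C}}
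\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\begin{document}

\title{The path components of the algebraic $K$-theory\\ of motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  In characteristic zero, the Grothendieck ring of varieties surjects onto
  the path components of the Waldhausen $K$-theory of $\Aff^1$-homotopy
  theory. The target is computed here in terms of Chow correspondences and
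  $R$-equivalence, up to a $2$-primary torsion group which vanishes for
  nonreal fields, number fields and real closed fields. The surjection is
  never injective. For motivic $T$-spectra the corresponding answer is the
  Grothendieck ring of integral Chow motives.
\end{abstract}

\section{Introduction}

Applying Waldhausen's $K$-theory \cite{Wa} to the $\Aff^1$-homotopy theory
of Morel and Voevodsky \cite{MV}, R\"ondigs attached a spectrum
$\AAA(F)=\AAA^\ifin(F)$ to a field $F$. His main result
\cite[Theorem 5.2]{Ro} states that, in characteristic zero, sending a smooth
projective $X$ to its class $\langle X_+\rangle$ defines a surjective ring
homomorphism
\[ \Phi_F\colon K_0(\Var_F)\rightarrow \pi_0\AAA(F). \]
This gives generators for $\pi_0\AAA(F)$. The aim here is to find the
relations.

They are encoded in an additive category $\bC_F$ whose objects are the smooth
projective $F$-schemes. A morphism from a connected $X$ to $Y$ is a pair
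\[ (\gamma,z)\in \CH_{\dim X}(X\times Y)\times \ZZ\bigl[Y(F(X))/R\bigr] \]
such that $\gamma$ and $z$ have the same image in $\CH_0(Y_{F(X)})$. Here $R$
denotes Manin's $R$-equivalence. Let $\GW(F)$ be the Grothendieck-Witt ring.
Its Picard group is $2$-primary torsion. It vanishes if $F$ is not formally
real, or is algebraic over $\QQ$, or has transcendence degree at most two over
a real closed field (Lemma~\ref{lem:pic}).

\begin{maintheorem}\label{main:1}
  Let $F$ be a field of characteristic zero. The assignment
  $\langle X_+\rangle\mapsto [X]$ defines a surjective ring homomorphism
  \[ \pi_0\AAA(F)\rightarrow K_0(\bC_F) \]
  whose kernel is a subquotient of $\Pic(\GW(F))$. If $\Pic(\GW(F))=0$, it is
  an isomorphism, and the kernel of $\Phi_F$ consists precisely of the
  differences $[X]-[Y]$ of smooth projective schemes such that
  $X\amalg Z\cong Y\amalg Z$ in $\bC_F$ for some $Z$.
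\end{maintheorem}

It is shown in \cite[Section 5]{Ro} that $\Phi_F$ fails to be injective after
passing to $T$-spectra, where the class $\LL$ of the affine line becomes
invertible. The injectivity of $\Phi_F$ itself is not decided there.

\begin{maintheorem}\label{main:2}
  For every field $F$ of characteristic zero, the kernel of $\Phi_F$ has
  infinite rank. The stable birational motivic measure of Larsen and Lunts
  does not factor through $\Phi_F$.
\end{maintheorem}

Both statements rest on a comparison of compact motivic $T$-spectra with
Voevodsky's geometric motives, with integral coefficients.

\begin{maintheorem}\label{main:3}
  Let $F$ be a perfect field of characteristic not two. There is an exact
  sequence
  \[ \Pic(\GW(F))\rightarrow K_0(\SH(F)^c)\rightarrow K_0(\DM(F)^c)\rightarrow 0, \]
  and the negative $K$-groups of the two categories agree. In particular,
  $K_0(\SH(F)^c)$ is isomorphic to the Grothendieck ring $K_0(\Chow_F)$ of
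  integral Chow motives if $F$ has characteristic zero and $\Pic(\GW(F))=0$.
\end{maintheorem}

One consequence, valid over every field of characteristic zero, is that the
quadratic Euler characteristic of a smooth projective variety depends only on
its integral Chow motive; see Section~\ref{sec:trace}.

The closest earlier results concern the functor $\SH(F)\to\DM(F)$. With
rational coefficients it is an equivalence for nonreal fields by a theorem of
Morel; see the end of \cite[Section 5]{Ro} for the effect on $K_0$. Integrally
it is far from an equivalence. Bachmann \cite{Ba1} proved, for instance for
fields of characteristic zero and finite $2$-cohomological dimension, that it
is conservative on compact objects and injective on Picard groups. Bondarko
\cite{Bo1} computed $K_0(\DM(F)^c)$ via the Chow weight structure. The Hopf map
$\eta$ obstructs such a weight structure on $\SH(F)^c$. The method here is to
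filter by dimension first, and to apply Bondarko's argument to the filtration
quotients. The study of such quotients at generic points goes back to
Beilinson \cite{Be} and Bondarko \cite{Bo2}. The use of powers of the
fundamental ideal to control $\eta$ is borrowed from \cite{Le2,Ba1}. The
passage to $S^1$-spectra relies on theorems of Bachmann \cite{Ba3}, building on
\cite{BY}, and of Levine \cite{Le1}.

Two questions remain open. The group $\Pic(\GW(F))$ is nonzero for some
formally real fields (compare \cite{Fi}), and it is not determined here whether
its image in Theorem~\ref{main:3} can be nonzero. Nor is $\Phi_F$ constructed
in positive characteristic; see \cite{ASS} for recent conditional results on
motivic measures in that case.

\section{$K$-theory of nilpotent extensions}

Categories in this section are small stable $\infty$-categories, and
``generate'' means generate as a thick subcategory. Nonconnective $K$-theory is
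denoted $\KK$. It is invariant under idempotent completion, commutes with
filtered colimits, and sends Verdier sequences to fiber sequences \cite{BGT}.
For an exact functor $f$, let $\KK(f)$ be the fiber of the induced map.

\begin{defn}
  An exact functor $f$ is {\em $1$-connected\/} if $\pi_n\KK(f)=0$ for all
  $n\leq 0$.
\end{defn}

Such functors are closed under composition and filtered colimits. If $f$ is
$1$-connected on a pair of thick subcategories and on the Verdier quotients,
then it is $1$-connected. The following criterion is standard; compare
\cite{Bo1,ES}.

\begin{lemma}\label{lem:nil}
  Let $\cC$ be generated by a set $\cG$ of objects which is closed under
  finite sums, and suppose that $\End(A)$ is connective for all $A\in\cG$.
  \begin{enumerate}
  \item For $n\leq 1$ one has $\KK_n(\cC)=\colim_{A\in\cG}\KK_n(\pi_0\End(A))$.
  \item Let $f\colon\cC\to\cC'$ be exact, and let $f(\cG)$ generate $\cC'$.
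    Suppose that for all $A\in\cG$ the spectrum $\End(fA)$ is connective and
    $\pi_0\End(A)\to\pi_0\End(fA)$ is surjective with nilpotent kernel. Then
    $f$ is $1$-connected.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Up to idempotent completion, $\cC$ is the filtered union of the categories
  of perfect $\End(A)$-modules. A connective ring spectrum has the same
  $\KK_n$ as its $\pi_0$ for $n\leq 1$; this is classical for $n=0,1$ and is
  \cite[Theorem 9.53]{BGT} for $n<0$. A surjection of rings with nilpotent
  kernel is surjective on $\KK_1$ and bijective on $\KK_n$ for $n\leq 0$
  \cite[Chapters II and III]{We}.
\end{proof}

\begin{lemma}\label{lem:pullback}
  Let $f\colon\cS\to\cD$ be exact, let $\cS'\subset\cS$ be thick, and let
  $\cD'\subset\cD$ be generated by $f(\cS')$. Set
  $\cP=\cS/\cS'\times_{\cD/\cD'}\cD$. Then the image of the canonical functor
  $g\colon\cS\to\cP$ generates $\cP$, and $\KK(g)\simeq\KK(\cS'\to\cD')$.
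\end{lemma}

\begin{proof}
  The kernel of the projection $\cP\to\cS/\cS'$ is $\cD'$. Maps from objects
  of $\cD'$ to an object $(S,D)$ of $\cP$ are the same as maps to $D$. Mapping
  spectra in the Verdier quotients by $\cD'$ are filtered colimits indexed by
  such maps, and filtered colimits commute with pullbacks. Hence
  $\cP/\cD'\to\cS/\cS'$ is fully faithful. The functor induced by $g$ is a
  right inverse, so both are equivalences. Both claims follow.
\end{proof}

Two facts on quadratic forms will be needed. Let $K$ be a field of
characteristic not two, let $I(K)\subset\GW(K)$ be the augmentation ideal, and
set $u=1-\langle -1\rangle$. Then
\begin{equation}\label{eq:pfister}
  I^n(K)=u\,I^{n-1}(K)\qquad\text{if } n>\cd_2K(\sqrt{-1}).
\end{equation}
Indeed, $I^n(K(\sqrt{-1}))=0$ by the Milnor conjecture \cite{OVV} and the
Arason-Pfister theorem. An anisotropic $n$-fold Pfister form which is split by
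$K(\sqrt{-1})$ is the product of $\langle 1,1\rangle$ and an $(n-1)$-fold
Pfister form \cite[Chapters VII and X]{Lam}.

\begin{lemma}\label{lem:pic}
  Let $F$ be a field of characteristic not two. Then $\KK_n(\GW(F))=0$ for
  $n<0$. The kernel of the rank map $K_0(\GW(F))\to\ZZ$ is $\Pic(\GW(F))$, and
  this group is $2$-primary torsion. It vanishes if $F$ is not formally real
  or if $\cd_2F(\sqrt{-1})\leq 2$.
\end{lemma}

\begin{proof}
  Let $\Omega$ be the profinite space of orderings of $F$, and let $B$ be the
  ring of continuous functions $\Omega\amalg\{\ast\}\to\ZZ$. Signatures and
  rank define a map $\GW(F)\to B$, whose kernel is nil by Pfister's
  local-global principle. So $\GW(F)$ may be replaced by its image $\Lambda$.
  It is a filtered union of rings $\Lambda'\subset\ZZ^r$, each generated by
  finitely many vectors with entries $\pm1$ which separate the coordinates.
  Such a ring contains $\mathfrak{c}=2^m\ZZ^r$ for some $m\geq 1$, and
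  $\Lambda'/\mathfrak{c}$ is a finite local ring. The map
  $K_0(\ZZ^r)\to K_0(\ZZ^r/\mathfrak{c})$ is bijective. The Mayer-Vietoris
  sequence of the conductor square therefore shows that $\KK_n(\Lambda')=0$
  for $n<0$, and that the reduced $K_0$ of $\Lambda'$ is a quotient of the
  $2$-group $(\ZZ^r/\mathfrak{c})^\times$. As $\Lambda'$ is connected of
  dimension one, its reduced $K_0$ is $\Pic(\Lambda')$.

  If $\Omega$ is empty, then $\Lambda=\ZZ$. Suppose that
  $\cd_2F(\sqrt{-1})\leq2$. Every clopen subset of $\Omega$ is a finite
  disjoint union of sets $\{a_1<0,\dotsc,a_n<0\}$ with $n\geq 2$. The
  signature of $\prod_i(1-\langle a_i\rangle)$ is $2^n$ times the
  characteristic function of this set, and this form lies in $u^{n-2}I^2(F)$
  by~(\ref{eq:pfister}). Hence $4B\subset\Lambda$. The conductor square for
  $4B$ exhibits $\Pic(\Lambda)$ as a quotient of the cokernel of
  $B^\times\to(B/4B)^\times$, which is zero.
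\end{proof}

\section{$\Aff^1$-homotopy theory at generic points}

Let $F$ be a perfect field. From now on a {\em variety\/} is smooth and
connected. Let $\bT$ be any of the three categories
\[ \SH^{S^1}(F)\xrightarrow{\ \sigma\ }\SH(F)\xrightarrow{\ M\ }\DM(F) \]
of motivic $S^1$-spectra, $T$-spectra, and motives. Write $X\{j\}$ for the
image of $X_+\wedge\Gm^{\wedge j}$ in $\bT$, where $j\in\ZZ$, and $j\geq 0$ in
the case of $S^1$-spectra. These objects are compact generators.

Each category carries its homotopy $t$-structure. The hearts consist of
strictly $\Aff^1$-invariant sheaves, homotopy modules, and homotopy modules
with transfers, respectively. For $N$ in the heart, $N_{-j}$ is the sheaf
$X\mapsto[X\{j\},N]$. The following facts can be found in
\cite{MV,Mo1,Mo2,De1}.
\begin{enumerate}
\item[(H1)] The objects $X\{j\}$ are connective. The functors
  $N\mapsto N_{-j}(F(X))$ are exact and preserve sums. For every $E\in\bT$,
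  \[ \colim_U\,[U\{j\}[n],E]=(\pi_nE)_{-j}(F(X)), \]
  where $U$ runs through the dense open subsets of $X$.
\item[(H2)] For $U\subset X$ dense and open, the cofiber of
  $U\{j\}\to X\{j\}$ is a finite iterated extension of objects $Z\{j+c\}[c]$,
  where $Z\subset X$ is a locally closed subvariety of codimension $c\geq1$.
  This is homotopy purity, applied to a stratification of $X\smallsetminus U$
  by varieties with trivial normal bundles.
\item[(H3)] The right adjoints of $\sigma$ and $M$ are $t$-exact. On hearts,
  the former is $N\mapsto N_0$ and the latter forgets transfers.
\end{enumerate}

\begin{defn}
  A {\em family\/} is a set $\Sigma$ of pairs $(X,j)$, with $X$ a variety,
  such that $(Z,j+c)\in\Sigma$ whenever $(X,j)\in\Sigma$ and $Z\subset X$ is a
  locally closed subvariety of codimension $c\geq0$. An inclusion
  $\Sigma'\subset\Sigma$ of families is a {\em step\/} if all these pairs with
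  $c\geq1$ lie in $\Sigma'$. Let $\bT_\Sigma$ be the thick subcategory
  generated by the $X\{j\}$ with $(X,j)\in\Sigma$. An object $N$ of the heart
  is {\em $\Sigma$-null\/} if $N_{-j}(F(X))=0$ for all $(X,j)\in\Sigma$.
\end{defn}

An object of $\bT$ is {\em $\Sigma$-local\/} if it is right orthogonal to
$\bT_\Sigma$. Let $L_\Sigma$ be the localization onto the $\Sigma$-local
objects.

\begin{lemma}\label{lem:null}
  Let $\Sigma$ be a family.
  \begin{enumerate}
  \item An object $E$ is $\Sigma$-local if and only if every $\pi_nE$ is
    $\Sigma$-null.
  \item For $N$ in the heart, the cokernel of
    \[ \bigoplus_{(Z,l)\in\Sigma}\ \bigoplus_{s\in N_{-l}(Z)}\pi_0(Z\{l\})
       \rightarrow N \]
    is the universal $\Sigma$-null object receiving a map from $N$. It will be
    called the largest $\Sigma$-null quotient of $N$.
  \item If $E$ is connective, then so is $L_\Sigma E$, and $\pi_0L_\Sigma E$
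    is the largest $\Sigma$-null quotient of $\pi_0E$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $E$ is local, its homotopy objects are null by (H1). For the converse,
  let $(X,j)\in\Sigma$ and argue by induction on $\dim X$. By (H2), the
  restriction $[X\{j\}[n],E]\to[U\{j\}[n],E]$ is bijective for every dense
  open $U$. Hence the source is zero by (H1).

  Every element of $N_{-l}(F(Z))$ is defined on a dense open subset of $Z$, so
  the cokernel in the second statement is null. It is universal because null
  objects are local.

  By the first statement, $\tau_{<0}L_\Sigma E$ is local. If $E$ is
  connective, the truncation map $L_\Sigma E\to\tau_{<0}L_\Sigma E$ vanishes
  on $E$. Hence it is zero, and $L_\Sigma E$ is connective. Finally,
  $\pi_0L_\Sigma E$ is null and has the required universal property.
\end{proof}

\begin{proposition}\label{prop:step}
  Let $\Sigma'\subset\Sigma$ be a step. Let $A=\bigoplus_\nu X_\nu\{i_\nu\}$
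  and $B$ be finite sums of generators of $\bT_\Sigma$, and write $h(B)$ for
  the largest $\Sigma'$-null quotient of $\pi_0B$. The spectrum of maps from
  $A$ to $B$ in $\bT_\Sigma/\bT_{\Sigma'}$ is connective, and its $\pi_0$ is
  \[ \Hom(h(A),h(B))\cong\bigoplus_\nu h(B)_{-i_\nu}(F(X_\nu)). \]
  The identification with $\Hom(h(A),h(B))$ is compatible with composition.
\end{proposition}

\begin{proof}
  Write $L=L_{\Sigma'}$. By the Neeman-Thomason localization theorem, the
  spectrum in question is the spectrum of maps from $A$ to $LB$ in $\bT$. For
  every $\Sigma'$-local $E$, (H1) and (H2) give
  \[ [A[n],E]\cong\bigoplus_\nu(\pi_nE)_{-i_\nu}(F(X_\nu)). \]
  Apply this to $LB$ and to $h(B)$, and use Lemma~\ref{lem:null}. It follows
  that the spectrum is connective, and that $[A,LB]\to[A,h(B)]$ is bijective.
  The latter group is $\Hom(h(A),h(B))$, and the resulting bijection is
  induced by the functor $\pi_0L$.
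\end{proof}

\section{Algebraic $K$-theory of motivic spectra}

For $q\in\ZZ\cup\{-\infty\}$, let $\cH_q\subset\SH(F)$ and
$\cD_q\subset\DM(F)$ be the thick subcategories generated by all $X\{j\}$ with
$j\geq q$. For $q\geq0$, define $\cS_q\subset\SH^{S^1}(F)$ in the same way.
Thus $\cS_0$, $\cH_{-\infty}$, and $\cD_{-\infty}$ are the categories of
compact objects. The comparison of $\cH_q$ with $\cD_q$ uses three known
results.
\begin{enumerate}
\item[(R1)] Forgetting transfers identifies the heart of $\DM(F)$ with the full
  subcategory of homotopy modules on which $\eta$ acts as zero \cite{De2}.
  Hence $\pi_0(ME)=\pi_0(E)/\eta$ for connective $E$.
\item[(R2)] Let $\rho=[-1]\in K_1^\MW(F)$. Then $\SH(F)[\rho^{-1}]$ is
  equivalent to the category of sheaves of spectra on the space of orderings
  of $F$, and the unit corresponds to the constant sphere
  \cite[Theorem 35]{Ba2}.
\item[(R3)] Varieties are dualizable in $\SH(F)$ in characteristic zero
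  \cite{Ri}, and in $\SH(F)[1/p]$ in characteristic $p$
  \cite[Appendix B]{LYZ}.
\end{enumerate}

\begin{theorem}\label{thm:stable}
  Let $F$ be a perfect field of characteristic not two, and let $j_0\geq q$ be
  an integer. The group $\pi_n\KK(\cH_q\to\cD_q)$ vanishes for $n<0$. The
  inclusion of the thick subcategory generated by $\one\{j_0\}$ induces a
  surjection
  \[ \Pic(\GW(F))\rightarrow\pi_0\KK(\cH_q\to\cD_q). \]
\end{theorem}

\begin{proof}
  Let $\Sigma_{-1}=\{(\Spec F,j_0)\}$. For $n\geq0$, let $\Sigma_n$ consist of
  all $(X,j)$ with $\dim X\leq n$ and $j\geq q$. Each inclusion
  $\Sigma_{n-1}\subset\Sigma_n$ is a step. By Morel's theorem, the
  endomorphism spectrum of $\one\{j_0\}$ is connective with $\pi_0=\GW(F)$,
  and $M$ induces the rank map $\GW(F)\to\ZZ$. By Lemmas~\ref{lem:nil}
  and~\ref{lem:pic}, the relative $K$-theory of
  $\SH_{\Sigma_{-1}}\to\DM_{\Sigma_{-1}}$ has $\pi_0=\Pic(\GW(F))$ and no
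  negative homotopy groups. It remains to prove that
  \begin{equation}\label{eq:modunit}
    \cH_q/\SH_{\Sigma_{-1}}\rightarrow\cD_q/\DM_{\Sigma_{-1}}
  \end{equation}
  is $1$-connected. Both sides commute with filtered unions of perfect fields,
  by continuity (\cite[Appendix C]{Ho}, \cite[Section 11.1]{CD}). Hence one
  may assume that $F$ is the perfect closure of a finitely generated field. It
  suffices to show that
  $\SH_{\Sigma_n}/\SH_{\Sigma_{n-1}}\to\DM_{\Sigma_n}/\DM_{\Sigma_{n-1}}$
  satisfies the hypotheses of Lemma~\ref{lem:nil} for every $n\geq0$.

  Let $A=\bigoplus_\nu X_\nu\{i_\nu\}$ be a finite sum of generators of
  $\SH_{\Sigma_n}$, and put $h=h(A)$. Both endomorphism spectra are connective
  by Proposition~\ref{prop:step}. Quotients of null objects are null, so (R1)
  gives $h(MA)=h/\eta h$. The map on $\pi_0$ is thus
  $\End(h)\to\End(h/\eta h)$. It is surjective, by the description through
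  generic sections in Proposition~\ref{prop:step}. Its kernel $J$ consists of
  the endomorphisms with image in $\eta h$. Morphisms of homotopy modules
  commute with $\eta$, so the elements of $J^N$ have image in $\eta^Nh$. To
  prove that $J$ is nilpotent, it therefore suffices to find an $N$ with
  \begin{equation}\label{eq:goal}
    (\eta^Nh)_{-i_\nu}(F(X_\nu))=0\qquad\text{for all }\nu.
  \end{equation}

  First, a power of $u$ annihilates $h$. Let $L=L_{\Sigma_{n-1}}$. Since
  $u=-\eta\rho$, the element $\rho$ acts invertibly on $(LA)[u^{-1}]$. This
  object is right orthogonal to all shifts of the compact object
  $\one\{j_0\}$, because $LA$ is. By (R2) it corresponds to a sheaf of spectra
  on a profinite space whose global sections vanish. The sections over any
  clopen subset are a retract of the global sections, so this sheaf is zero.
  As $A$ is compact, some $u^k$ annihilates the map $A\to LA$. Hence $u^kh=0$.

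  Recall that $\pi_0\one=K_*^\MW$. Let $Q_N$ be the homotopy module
  $\eta^N(K^\MW_*/u^k)$. The functor $\pi_0(A\wedge-)$ is right exact on the
  heart, and $\pi_0(A\wedge K^\MW_*/u^k)=\pi_0(A)/u^k$ surjects onto $h$.
  Consequently $\eta^Nh$ is a quotient of $\pi_0(A\wedge Q_N)$. Suppose that
  $F$ has characteristic zero. By (R3) and (H1), the group in~(\ref{eq:goal})
  is a quotient of
  \begin{equation}\label{eq:dual}
    \colim_{U\subset X_\nu}\,[U\{i_\nu\}\wedge A^\vee,Q_N].
  \end{equation}
  The dual $A^\vee$ is compact, so it lies in the thick subcategory generated
  by finitely many objects $Y_\mu\{j_\mu\}$. Let $\Sigma''$ be the smallest
  family containing $(W,i_\nu+j_\mu)$ for all $\nu,\mu$ and all components $W$
  of $X_\nu\times Y_\mu$. There is a $D$ such that $\dim Z\leq D$ and
  $\lvert l\rvert\leq D$ for all $(Z,l)\in\Sigma''$. Every
  $U\{i_\nu\}\wedge A^\vee$ lies in $\SH_{\Sigma''}$. So by
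  Lemma~\ref{lem:null}, the group~(\ref{eq:dual}) vanishes once $Q_N$ is
  $\Sigma''$-null. The same argument applies in odd characteristic $p$, within
  $\SH(F)[1/p]$. Indeed, for $N\geq1$ the object $Q_N$ is a module over the
  Witt ring of $F$, hence is annihilated by a power of two.

  It remains to show that $Q_N$ is $\Sigma''$-null for large $N$. Let $K$ be a
  function field of transcendence degree at most $D$ over $F$, and let
  $\lvert m\rvert\leq D<N$. The group $K^\MW_{m+N}(K)$ is generated by symbols
  $[a_1]\dotsm[a_{m+N}]$, and $\eta[a]=\langle a\rangle-1$. Therefore
  \[ \eta^NK^\MW_{m+N}(K)\subset I^{N-D}(K)\cdot K^\MW_m(K). \]
  By the assumption on $F$, there is a bound $c$ for $\cd_2K(\sqrt{-1})$
  depending only on $F$ and $D$. If $N>D+c+k$, then
  $I^{N-D}(K)\subset u^k\GW(K)$ by~(\ref{eq:pfister}). Thus $(Q_N)_m(K)=0$,
  which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:3}]
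  Take $q=-\infty$ and $j_0=0$ in Theorem~\ref{thm:stable}, and use the long
  exact sequence of homotopy groups. In characteristic zero,
  $K_0(\DM(F)^c)\cong K_0(\Chow_F)$ by \cite{Bo1}.
\end{proof}

For the rest of the paper $F$ has characteristic zero. The passage to
$S^1$-spectra requires two further results. The first one is
\cite[Theorem 1.1]{Ba3} for $n=2$, translated to $S^1$-spectra by Morel's
Hurewicz theorem.

\begin{theorem}[Bachmann]\label{thm:bachmann}
  For every variety $Y$ and every $j\geq2$, the map of sheaves
  $\pi_0(Y\{j\})_{-2}\to\pi_0(\sigma Y\{j\})_{-2}$ is an isomorphism.
\end{theorem}

\begin{proposition}\label{prop:two}
  The functor $\sigma\colon\cS_2\to\cH_2$ is $1$-connected.
\end{proposition}

\begin{proof}
  Filter both sides by the families $\Sigma_{-1}=\emptyset$ and
  $\Sigma_n=\{(X,j):\dim X\leq n,\ j\geq2\}$. Let $A$ be a finite sum of
  generators for $\Sigma_n$. Lemma~\ref{lem:null} presents $h(A)$ and
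  $h(\sigma A)$ as cokernels. By Theorem~\ref{thm:bachmann}, the two sums are
  indexed by the same set, and the two presentations become isomorphic after
  applying the exact functor $(-)_{-2}$. Hence
  $h(A)_{-i}\cong h(\sigma A)_{-i}$ for all $i\geq2$. By
  Proposition~\ref{prop:step} and Lemma~\ref{lem:nil}, $\sigma$ is
  $1$-connected on each filtration quotient.
\end{proof}

Let $\omega\colon\DM(F)\to\SH^{S^1}(F)$ be the right adjoint of $M\sigma$. Let
$f_n$ and $s_n$ denote the effective covers and slices of $S^1$-spectra. Levine
\cite[Theorem 2 and Section 9]{Le1} constructs a tower for $s_nE$, $n\geq1$, by
applying the Postnikov tower to the coefficients $\Omega^n_Ts_nE$ in the
homotopy coniveau model. He proves that each layer is the image under $\omega$
of an effective motive. If $N$ is a strictly $\Aff^1$-invariant sheaf with
$N_{-2}=0$, then $f_2N=0$, and $\Omega_Ts_1N=N_{-1}[-1]$ is concentrated in one
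degree. The tower for $s_1N=f_1N$ then has a single layer, which gives the
following special case.

\begin{theorem}[Levine]\label{thm:levine}
  If $N$ is a strictly $\Aff^1$-invariant sheaf with $N_{-2}=0$, then
  $f_1N\simeq\omega V$ for some $V\in\DM(F)$.
\end{theorem}

\begin{proposition}\label{prop:one}
  The functor $\cS_1/\cS_2\to\cD_1/\cD_2$ is $1$-connected.
\end{proposition}

\begin{proof}
  Consider the step $\{j\geq2\}\subset\{j\geq1\}$. Let $A=Y\{1\}$ for a smooth
  scheme $Y$, and set $N=h(A)$ and $N'=h(M\sigma A)$. There is a canonical map
  $\alpha\colon N\to N'_0$. By Proposition~\ref{prop:step} and
  Lemma~\ref{lem:nil}, it suffices to show that $N_{-1}(K)\to N'_{-1}(K)$ is
  bijective for every function field $K$ over $F$.

  Write $f_1N\simeq\omega V$. The motive $V$ is local for the family
  $\{j\geq2\}$, since $\omega V$ is. The map $A\to N$ lifts to $f_1N$, and the
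  adjoint $M\sigma A\to V$ of the lift induces a map $N'\to\pi_0V$. The
  composition
  \[ N\xrightarrow{\alpha}N'_0\rightarrow\pi_0(\omega V)\rightarrow N \]
  commutes with the epimorphism $\pi_0A\to N$. So it is the identity, and
  $\alpha$ is injective.

  By Voevodsky's cancellation theorem, $N'_{-1}(K)$ is a quotient of the
  zeroth Suslin homology of $Y_K$. Hence it is generated by the classes of
  closed points $y\in Y_K$. Such a class is the transfer along $K(y)/K$ of the
  class of the rational point $y\in Y(K(y))$, and the latter comes from
  $N_{-1}(K(y))$. A primitive element of $K(y)/K$ determines Morel's geometric
  transfer $N_{-1}(K(y))\to N_{-1}(K)$, which is natural in the sheaf $N$
  \cite[Chapter 4]{Mo2}. On $N'_{-1}$ it agrees with the given transfer, by
  reciprocity on $\PP^1_K$ \cite{De1}. Thus $y$ lies in the image of
  $N_{-1}(K)$.
\end{proof}

\begin{corollary}\label{cor:one}
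  The group $\pi_n\KK(\cS_1\to\cD_1)$ vanishes for $n<0$ and is a quotient of
  $\Pic(\GW(F))$ for $n=0$.
\end{corollary}

\begin{proof}
  The same statement holds for $\cS_2\to\cH_2\to\cD_2$, by
  Proposition~\ref{prop:two} and Theorem~\ref{thm:stable}. Now apply
  localization and Proposition~\ref{prop:one}.
\end{proof}

\section{Grothendieck rings}

Kahn and Sujatha \cite[Theorem 6.6.3]{KS} showed that, after inverting
birational morphisms in the category of varieties, the set of morphisms from
$X$ to a projective $Y$ is $Y(F(X))/R$. This defines the composition of the
second components in the category $\bC_F$ of the introduction. The first
components compose as Chow correspondences. Disjoint union is the direct sum in
$\bC_F$, and the product of schemes makes $K_0(\bC_F)$ a ring. Let
$\bC_F^\natural$ be the idempotent completion.

\begin{theorem}\label{thm:compact}
  Let $F$ be a field of characteristic zero. There is an exact sequence
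  \[ \Pic(\GW(F))\rightarrow K_0(\cS_0)\rightarrow K_0(\bC_F^\natural)\rightarrow0 \]
  in which the second map sends the class of $X_+$ to $[X]$ for every smooth
  projective $X$.
\end{theorem}

\begin{proof}
  Set $\cP=\cS_0/\cS_1\times_{\cD_0/\cD_1}\cD_0$. Lemma~\ref{lem:pullback} and
  Corollary~\ref{cor:one} give an exact sequence
  \begin{equation}\label{eq:P}
    \Pic(\GW(F))\rightarrow K_0(\cS_0)\rightarrow\KK_0(\cP)\rightarrow0.
  \end{equation}
  Projective varieties generate $\cS_0$, by resolution of singularities, (H2),
  and induction on the dimension. Hence their images generate $\cP$.

  Let $X$ and $Y$ be projective varieties, with $d=\dim Y$. The spectra of
  maps from $X$ to $Y$ in the three categories defining $\cP$ are as follows.
  \begin{enumerate}
  \item In $\cD_0$, the $n$-th homotopy group is $H^{2d-n}(X\times Y,\ZZ(d))$
    by duality. It vanishes for $n<0$ and is $\CH_{\dim X}(X\times Y)$ for
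    $n=0$.
  \item One has $\pi_0(MY)_{-j}(K)=H^{2d-j}(Y_K,\ZZ(d-j))$, which vanishes for
    $j>0$. By Proposition~\ref{prop:step}, the mapping spectrum in
    $\cD_0/\cD_1$ is connective with $\pi_0=\CH_0(Y_{F(X)})$.
  \item By \cite{Ko}, the zeroth homotopy sheaf of the $S^1$-spectrum $Y_+$ is
    the birational sheaf $X\mapsto\ZZ[Y(F(X))/R]$. Its contraction vanishes.
    So the mapping spectrum in $\cS_0/\cS_1$ is connective with
    $\pi_0=\ZZ[Y(F(X))/R]$. Composition is the one of \cite{KS}, since
    birational morphisms become invertible in $\cS_0/\cS_1$.
  \end{enumerate}
  The restriction $\CH_{\dim X}(X\times Y)\to\CH_0(Y_{F(X)})$ is surjective.
  The Mayer-Vietoris sequence then shows, for every smooth projective scheme
  $X$, that $\End_\cP(X)$ is connective and that
  \[ \pi_0\End_\cP(X)\rightarrow\End_{\bC_F}(X) \]
  is surjective. The kernel is the image of the boundary map from
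  $\pi_1\End_{\cD_0/\cD_1}(X)$. This boundary map is a map of bimodules over
  $\pi_0\End_\cP(X)$, and the kernel acts as zero on its source. So the kernel
  has square zero. Lemma~\ref{lem:nil} now gives
  \[ \KK_0(\cP)\cong\colim_XK_0(\End_{\bC_F}(X))\cong K_0(\bC_F^\natural).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:1}]
  By \cite[Proposition 2.12, Remark 4.4]{Ro}, $\pi_0\AAA(F)$ is the
  Grothendieck group of the $S^1$-spectra which are weakly equivalent to finite
  cell spectra. These form the triangulated subcategory of $\SH^{S^1}(F)$
  generated by the objects $X_+$. It is dense in $\cS_0$, so
  $\pi_0\AAA(F)\to K_0(\cS_0)$ is injective by Thomason's theorem
  \cite[Corollary 2.3]{Th}. Its image is generated by the projective varieties
  \cite[Theorem 5.2]{Ro}. Likewise, $K_0(\bC_F)$ is the subgroup of
  $K_0(\bC_F^\natural)$ generated by the projective varieties. Restricting the
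  sequence of Theorem~\ref{thm:compact} yields the surjection and the
  statement on its kernel. The surjection is multiplicative, since both
  products are induced by the product of schemes.

  Every element of $K_0(\Var_F)$ is a difference of classes of smooth
  projective schemes \cite{Bi}. Two objects of an additive category have the
  same class in $K_0$ if and only if they are stably isomorphic. This gives
  the description of the kernel of $\Phi_F$.
\end{proof}

The same argument settles the case of the surjection
$K_0(\Var_F)[\LL^{-1}]\to\pi_0\AAA_T^\ifin(F)$ from \cite[Theorem 5.4]{Ro}.

\begin{corollary}
  Let $F$ be a field of characteristic zero with $\Pic(\GW(F))=0$. Then
  $\pi_0\AAA^\ifin_T(F)$ is isomorphic to the image of the Gillet-Soul\'e
  motivic measure $K_0(\Var_F)[\LL^{-1}]\to K_0(\Chow_F)$ \cite{GS}. The two
  motivic measures have the same kernel.
\end{corollary}

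\begin{proof}
  By Thomason's theorem and Theorem~\ref{main:3}, $\pi_0\AAA^\ifin_T(F)$
  embeds in $K_0(\Chow_F)$. The two measures agree on projective varieties.
\end{proof}

An element of the kernel of $\Phi_F$ will be obtained as a product of two
factors, one vanishing in $\cS_0/\cS_1$ and the other in $\cD_0$. The first
factor comes from the classical tori of Swan and Voskresenski\u{\i} which are
retract rational but not stably rational; compare also
\cite[Remark 4.3.10]{Ma}. The second comes from isogenies, in the spirit of
\cite[Proposition 7.9]{Ni}.

Choose an elliptic curve $B$ over $\QQ$ with complex multiplication. The group
$G=\ZZ/23$ is the group of a regular Galois extension of $\QQ(t)$
\cite[Chapter 4]{Se}. Pulling back along a double cover $B\to\PP^1$ gives a
geometrically connected Galois cover $B'\to B$ with group $G$, possibly
ramified. The ring $\ZZ[\zeta_{23}]$ has class number three. By Rim's theorem,
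there is a finitely generated projective $\ZZ[G]$-module $P$ such that the
$\ZZ[\zeta_{23}]$-module $P/P^G$ is not stably free. Let $\Theta$ be the torus
over $\QQ(B)$ which is split by $\QQ(B')$ and has character lattice $P$. Choose
a projective variety $X$ over $\QQ$ with a morphism $f\colon X\to B$ whose
generic fiber is birational to $\Theta$.

\begin{lemma}\label{lem:torus}
  The cofiber of $f_+\colon X_+\to B_+$ lies in $\cS_1$. If $k$ is
  algebraically closed of characteristic zero and $V$ is an abelian variety
  over $k$, then $X_k\times V$ is not stably birational to an abelian variety.
\end{lemma}

\begin{proof}
  As $P$ is projective, $\Theta$ is a direct factor of a quasi-trivial torus,
  which is open in an affine space. Spreading out, one finds a dense open
  $U\subset B$ and a torus $\Theta_U$ over $U$ which is a retract, over $U$,
  of a dense open subscheme of some $\Aff^m_U$. Dense open embeddings and the
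  projection $\Aff^m_U\to U$ are invertible in $\cS_0/\cS_1$. Hence so is the
  retract $\Theta_U\to U$, and therefore so is $f$.

  The map $X_k\times V\to B_k\times V$ is the Albanese map, since its generic
  fiber is geometrically rational. Suppose that $X_k\times V$ is stably
  birational to an abelian variety. Birational maps commute with Albanese
  maps, so $\Theta$ becomes stably rational over $k(B\times V)$. The extension
  $k(B'\times V)$ of this field still has group $G$. By Voskresenski\u{\i}'s
  criterion \cite[Section 4.7]{Vo}, there is an exact sequence
  $0\to P\to P_1\to P_2\to0$ with permutation $G$-lattices $P_1$ and $P_2$. It
  splits, because the dual of $P$ is projective. The additive functor
  $N\mapsto N/N^G$ sends permutation lattices to free
  $\ZZ[\zeta_{23}]$-modules. Thus $P/P^G$ is stably free, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:2}]
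  The modular curve $X_1(6)$ is rational. Hence there is an elliptic curve $E$
  over $\QQ$, without complex multiplication, which has a rational point of
  order six. For $d=2,3,6$, let $E_d$ be the quotient of $E$ by the resulting
  subgroup of order $d$. Let $D\in\cS_0$ be the total cofiber of the square of
  isogenies
  \[ \begin{array}{ccc}
       E&\longrightarrow&E_2\\
       \downarrow&&\downarrow\\
       E_3&\longrightarrow&E_6.
     \end{array} \]
  The motive of an elliptic curve has a natural filtration with three
  quotients, on which multiplication by $d$ acts as $1$, $d$, and $d^2$. So an
  isogeny of degree $d$ induces an equivalence of motives once $d$ is
  inverted. The horizontal maps have degree two and the vertical maps have
  degree three. It follows that the motive of $D$ vanishes after inverting $2$
  and also after inverting $3$. Hence it is zero.

  For $n\geq0$, set
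  \[ z_n=[B]^n\,\bigl([X]-[B]\bigr)\,\bigl([E]-[E_2]-[E_3]+[E_6]\bigr)
     \in K_0(\Var_\QQ). \]
  Up to sign, $\Phi_\QQ(z_n)$ is the class of
  $B^n_+\wedge\operatorname{cofib}(f_+)\wedge D$. This object lies in $\cS_1$
  by Lemma~\ref{lem:torus}, and its motive is zero. So its image in $\cP$ is
  zero. Since $\Pic(\GW(\QQ))=0$, the sequence~(\ref{eq:P}) and the
  injectivity of $\pi_0\AAA(\QQ)\to K_0(\cS_0)$ imply $\Phi_\QQ(z_n)=0$. By
  base change, $\Phi_F(z_n)=0$ for every $F$ of characteristic zero.

  Let $k$ be an algebraic closure of $F$. The Larsen-Lunts measure
  \cite{LL,Bi} maps $K_0(\Var_k)$ to the free abelian group on the stable
  birational classes over $k$. Nonisomorphic abelian varieties define distinct
  classes. Project onto the subgroup spanned by these classes. By
  Lemma~\ref{lem:torus}, the image of $z_n$ is
  \[ -[B^{n+1}\times E]+[B^{n+1}\times E_2]+[B^{n+1}\times E_3]
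     -[B^{n+1}\times E_6]. \]
  Over $k$, the curve $B$ is not isogenous to $E$, and $E$ is isomorphic to
  neither $E_2$ nor $E_3$, because $\End(E_k)=\ZZ$. Hence the first term does
  not cancel. Different $n$ involve different dimensions, so these images are
  linearly independent. Thus the $z_n$ are linearly independent in
  $K_0(\Var_F)$. Their stable birational classes are nonzero over $k$, hence
  over $F$.
\end{proof}

\section{The trace}\label{sec:trace}

Over a field of characteristic zero, compact and dualizable $T$-spectra
coincide. The categorical Euler characteristic is additive \cite{May}, and so
defines a ring homomorphism $\chi\colon K_0(\SH(F)^c)\to\GW(F)$. It is the
effect on path components of the trace map in \cite[Section 6]{Ro}. The Picard
group in Theorem~\ref{main:3} is invisible to it, so no assumption on the
orderings of $F$ is needed in the final statement.

\begin{corollary}
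  For every field $F$ of characteristic zero, $\chi$ factors uniquely through
  a ring homomorphism $K_0(\Chow_F)\to\GW(F)$. In particular, smooth
  projective varieties with isomorphic integral Chow motives have the same
  Euler characteristic in $\GW(F)$.
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:stable} with $j_0=0$, the kernel of the surjection
  $K_0(\SH(F)^c)\to K_0(\Chow_F)$ consists of classes $[\one_e]-[\one]$. Here
  $\one_e$ is the summand of some $\one^{\oplus r}$ defined by an idempotent
  matrix $e$ of rank one over $\GW(F)$. The Euler characteristic of $\one_e$
  is the trace of $e$. An idempotent matrix of constant rank one over a
  commutative ring has trace $1$, as one checks locally. Hence $\chi$ vanishes
  on the kernel.
\end{proof}

\end{document}
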